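\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\Sch}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
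\newcommand{\cX}{\mathcal X}
\newcommand{\KP}{\mathcal{KP}}
\newcommand{\fU}{\mathfrak U}
\newcommand{\g}{\mathfrak g}
\newcommand{\DR}{\mathsf D}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bp}{\mathbf p}
\newcommand{\br}{\mathbf r}
\newcommand{\bk}{\mathbf k}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\title[The full elliptic Hall algebra and Koszul-perverse sheaves]{The full elliptic Hall algebra and Koszul-perverse sheaves in large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a rigid monoidal abelian category whose Grothendieck ring is an integral form of the whole elliptic Hall algebra of Burban and Schiffmann, with both parameters $q,t$ generic. Its simple objects give a basis of this algebra with structure constants in $\N[q^{\pm1},(-t)^{\pm1}]$. The category is a large rank limit, along an ultrafilter, of the Koszul-perverse categories of Cautis and Williams for $\GL_N$ with adjoint matter. The main step is a bound on the composition factors of convolution products that is uniform in $N$. At $t=q$ we recover the HOMFLYPT skein algebra of the torus.
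\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cC$ be a monoidal abelian category in which the tensor product is exact and every object has finite length. The Grothendieck ring $K_0(\cC)$ has a preferred basis, given by the simple objects, and its structure constants are Jordan--H\"older multiplicities:
\[
[S]\cdot[S']=\sum_{S''}\,[S\otimes S':S'']\,[S''].
\]
Realizing an algebra in this way therefore equips it with an integral form and a positive basis.

In this paper we find such a realization of the elliptic Hall algebra. We treat the whole algebra, not only its positive half, and we keep both parameters generic. We first describe the algebra and the categories involved, and then state the results and outline the proof.

\subsection{The elliptic Hall algebra}

The algebra $\E=\E_{q,t}$ of Burban and Schiffmann \cite{BS} is the generic Drinfeld double of the spherical Hall algebra of an elliptic curve. It is defined over $\K=\Q(q,t)$ and has a generator $u_\bx$ for each nonzero $\bx\in\Z^2$. Products of generators, taken in a fixed order, give a basis indexed by finite multisets of nonzero vectors in $\Z^2$. We call these multisets \emph{labels}.

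The problem of categorifying $\E$ is discussed, for example, in the introduction of \cite{BLM}. Earlier results are of three kinds.
\begin{itemize}
\item \emph{The specialization $t=q$.} This is the HOMFLYPT skein algebra of the torus \cite{MS}. Cautis, Lauda, Licata, Samuelson and Sussan \cite{CLLSS} identified half of a central extension of it with the trace of the deformed Khovanov Heisenberg category. Mousaaid and Savage \cite{MoS} obtained both halves, at any integral central charge, from the categories of \cite{BSW}.
\item \emph{The positive half.} It is described by perverse sheaves on moduli of sheaves on an elliptic curve \cite{Sch}, and by coherent sheaves on commuting stacks \cite{SV13,PS}. Its relation to traces of affine Hecke categories is studied in \cite{GN,BLM}.
\item \emph{Representations.} Negu\c{t} \cite{Neg} and Zhao \cite{Zha} lifted commutation relations to functors between derived categories of Hilbert schemes and other moduli spaces. Zhao's result concerns the relation between the two halves.
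\end{itemize}
These works do not give a category whose decategorification is all of $\E_{q,t}$.

\subsection{Koszul-perverse sheaves}

Schiffmann and Vasserot \cite{SV11} mapped $\E$ onto the spherical double affine Hecke algebra of $\GL_N$, for every $N$. We call this map $\psi_N$. These quotients of $\E$ were categorified by Cautis and Williams \cite{CW}. Their category $\KP_N$ consists of \emph{Koszul-perverse} coherent sheaves on the space of triples \cite{BFM,BFN} for the adjoint representation of $\GL_N$. It has two shift functors $q$ and $\tau$, and $\tau$ decategorifies to $-t^{-1}$. Up to shifts, its simple objects $S_\bp$ are indexed by the labels with at most $N$ elements. We take $N$ odd, which avoids half-integral shifts.

We prove that convolution in $\KP_N$ stays bounded as $N$ grows.

\begin{theorem}\label{thm:bound}
For any labels $\bp,\bp'$ there is a finite multiset of triples $(i,j,\br)$ which, for all large odd $N$, contains the multiset of composition factors $q^i\tau^jS_\br$ of $S_\bp*S_{\bp'}\in\KP_N$.
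\end{theorem}

Positivity in each rank is not enough for this. Monomial symmetric Laurent polynomials form a positive basis in each rank, yet $(\sum x_i)(\sum x_i^{-1})$ contains $1$ with multiplicity $N$. Products of this kind, which involve both halves of $\E$, are the difficult ones. They have composition factors on strata whose codimension tends to infinity with $N$.

\subsection{The comparison}

Call a sequence of objects $A_N\in\KP_N$ \emph{bounded} if its composition factors are taken from one finite multiset, as in Theorem \ref{thm:bound}. Fix a nonprincipal ultrafilter $\fU$ on the odd positive integers. Let $\cC$ be the full subcategory of the ultraproduct $\prod_\fU\KP_N$ formed by the bounded sequences. This way of passing to the limit is Deligne's \cite{Del}. Put $R=\Z[q^{\pm1},t^{\pm1}]$. The following is our main result.

\begin{theorem}\label{thm:main}
The category $\cC$ is a rigid monoidal abelian category in which every object has finite length. Its simple objects are the $q^i\tau^jS_\bp$, where $i,j\in\Z$ and $\bp$ is any label. There is an isomorphism of algebras
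\[
K_0(\cC)\otimes_R\K\;\xrightarrow{\ \sim\ }\;\E_{q,t}.
\]
The images $b_\bp$ of the classes $[S_\bp]$ form a basis of $\E_{q,t}$ with the following properties.
\begin{enumerate}
\item We have $b_\bp b_{\bp'}\in\sum_\br\N[q^{\pm1},(-t)^{\pm1}]\,b_\br$, and the sum is finite.
\item For each $\bp$, we have $\psi_N(b_\bp)=[S_\bp]$ for $\fU$-almost all $N$.
\item The $R$-algebra $\bigoplus_\bp Rb_\bp$ is independent of $\fU$, and each $b_\bp$ takes only finitely many values as $\fU$ varies.
\end{enumerate}
\end{theorem}

The proof has three steps. We stratify the affine Grassmannian by the \emph{level} $\dim (L_0+L)/(L_0\cap L)$ of a lattice $L$, where $L_0$ is the standard lattice.

First, we control what happens inside one level. Each level maps smoothly to a product of nilpotent cones, modulo conjugation, that does not depend on $N$. This comparison was used for perverse coherent sheaves by Finkelberg and Fujita \cite{FF}.

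Second, we control the interaction between levels. A product of minuscule objects is computed by differential forms on a variety of chains of lattices. We bound its local cohomology along every level by a recursion that resembles Wick's theorem: an upward step is moved past a downward step, and parts of the two may cancel. The geometry of a single move is that of the stratified Mukai flop (see \cite{CKL}). Each cancellation contributes the cohomology of infinitely many bundles on a large Grassmannian, but Bott's theorem shows that only boundedly many matter in a given degree.

Third, an induction on labels transfers these estimates from products to simple objects, and at the same time bounds the composition factors.

\subsection{Specialization}

Setting $t=q$ connects $\cC$ with the algebra studied in \cite{MS,CLLSS}.

\begin{corollary}\label{cor:skein}
The specialization of $K_0(\cC)$ at $t=q$, with scalars extended to $\Q(q^{1/2})$, has a presentation with generators $w_\bx$ for $\bx\in\Z^2\setminus\{0\}$ and relations
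\begin{equation}\label{eq:skein}
[w_\bx,w_\by]=-\bigl(q^{d/2}-q^{-d/2}\bigr)w_{\bx+\by},\qquad d=\det(\bx\,\by).
\end{equation}
\end{corollary}

By \cite{MS}, this is the presentation of the HOMFLYPT skein algebra of the torus.

Our results concern $\E$ itself and not its central extension. We do not prove that the basis $\{b_\bp\}$ is independent of $\fU$, although we expect it to be.

The paper is organized as follows. Section \ref{sec:KP} recalls the categories $\KP_N$ and computes products of minuscule objects. Section \ref{sec:EHA} relates these products to $\E$. Section \ref{sec:local} carries out the first two steps above. Section \ref{sec:iso} carries out the third and proves Theorems \ref{thm:bound} and \ref{thm:main}. Section \ref{sec:skein} proves Corollary \ref{cor:skein}.

\section{Koszul-perverse sheaves}\label{sec:KP}

\subsection{Notation}

Throughout, $N=2\nu+1$ and $O=\C[[z]]$. Let $\Gr$ be the affine Grassmannian of $O$-lattices $L\subset\C((z))^N$, and let $L_0=O^N$. Sheaves are equivariant for $\GL_N(O)\rtimes\C^\times$, and functors between them are derived. We write $q$ for the character by which loop rotation acts on $z$, and also for the functor of tensoring with it.

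A \emph{weight} $\mu$ is a finite multiset of nonzero integers, and $|\mu|$ is the sum of their absolute values. If $\mu$ has at most $\dim W$ entries, then $\Sch^\mu W$ is the irreducible representation of $\GL(W)$ whose extremal weight is $\mu$ padded with zeros. It is a direct summand of a tensor product of $|\mu|$ factors $W$ and $W^*$.

Let $\bp$ be a label with at most $N$ elements. Pad it with zeros to a list $(\mu_1,\lambda_1),\dots,(\mu_N,\lambda_N)$. Let $\Gr^\lambda$ be the orbit of the lattice $z^\lambda L_0$, and let $W_r\subset\C^N$ be spanned by the basis vectors with $\lambda_i=r$. The stabilizer of $z^\lambda L_0$ has Levi factor $\prod_r\GL(W_r)\times\C^\times$. Let $\mu^r$ be the weight formed by the nonzero $\mu_i$ with $\lambda_i=r$, and let $\cV_\bp$ be the bundle on $\Gr^\lambda$ with fiber $\bigotimes_r\Sch^{\mu^r}W_r$. Every irreducible bundle on an orbit is uniquely of the form $q^i\cV_\bp$.

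The \emph{level} of $\bp$ is $n=\sum|\lambda_i|$. The dimension $d_\bp=\sum_{i<j}|\lambda_i-\lambda_j|$ of $\Gr^\lambda$ satisfies
\begin{equation}\label{eq:dim}
d_\bp/2=n\nu-\kappa,\qquad \kappa=\sum_{i<j,\ \lambda_i\lambda_j>0}\min(|\lambda_i|,|\lambda_j|).
\end{equation}
Here $0\le\kappa\le n^2$, and $n$ and $\kappa$ do not depend on $N$. Let $Y_n\subset\Gr$ be the closed union of the orbits of level at most $n$, and put $U_n=Y_n\setminus Y_{n-1}$.

We use perverse coherent sheaves for the middle perversity \cite{AB,BFM}. They form a finite length category, preserved by Grothendieck--Serre duality $\mathbb D$. For a bundle $\cV$ on an orbit of dimension $d$, the sheaf $\IC(\cV)$ is the unique perverse extension of $\cV[d/2]$ to the orbit closure with no nonzero subobject or quotient on the boundary. The simple objects are the $q^i\IC_\bp$, where $\IC_\bp=\IC(\cV_\bp)$. Tensoring with a vector bundle is t-exact and commutes with $\IC$.

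\subsection{The category $\KP_N$}

Put $\g=\mathfrak{gl}_N(O)$. Let $\cR\subset\Gr\times\g$ be the derived ind-scheme of pairs $(L,\xi)$ with $\xi L\subset L$. Sheaves on $\cR$ are also equivariant for the scaling of $\xi$. We write $\langle1\rangle$ for the corresponding twist, so that linear functions of $\xi$ have weight $\langle-1\rangle$, and we set $\tau=[1]\langle-1\rangle$. The stack $\cR/\GL_N(O)$ has two projections $p_1,p_2$ to $\g/\GL_N(O)$, which remember $(L_0,\xi)$ and $(L,\xi)$. They define the convolution product $*$.

Given a bounded coherent complex $A$ on $\cR$, push it forward to $\Gr\times\g$ and restrict to $\xi=0$. Decomposing by scaling weight, we write the result as $\bigoplus_{s\in\Z}\tau^s\Phi_s(A)$. This defines complexes $\Phi_s(A)$ on $\Gr$.

If $X$ is a smooth $\GL_N(O)$-variety, let $Z(X)\subset X\times\g$ be the derived zero locus of the section of $T_X\langle1\rangle$ given by the action. When $X$ is an orbit in $\Gr$, this is the classical part of $\cR$ over $X$.

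\begin{theorem}[{\cite[Theorems 1.1, 1.2, 6.1 and Sections 3--4]{CW}}]\label{thm:CW}
Bounded coherent complexes on $\cR$ carry a t-structure for which every $\Phi_s$ is t-exact with respect to the perverse t-structure on $\Gr$. Its heart $\KP_N$ has the following properties.
\begin{enumerate}
\item It is a finite length rigid monoidal abelian category under $*$.
\item Its simple objects are the $q^i\tau^jS_\bp$. Here $S_\bp$ is supported over $\overline{\Gr^\lambda}$, and away from the boundary it is $\cO_{Z(\Gr^\lambda)}\otimes\cV_\bp\langle d_\bp/2\rangle$.
\item The left and right duals are the two compositions of $\mathcal Hom(-,p_1^!\cO)$ with the involution that exchanges $L_0$ and $L$.
\end{enumerate}
\end{theorem}

Our $S_\bp$ differ from the simple objects chosen in \cite{CW} by powers of $q$ and $\tau$. The differential in the Koszul complex of $Z(X)$ vanishes at $\xi=0$. Hence
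\begin{equation}\label{eq:simple}
\Phi_s(\tau^jS_\bp)|_{\Gr^\lambda}\cong\Omega^{s-j+d_\bp/2}_{\Gr^\lambda}\otimes\cV_\bp\,[d_\bp/2].
\end{equation}
This is nonzero exactly when $|s-j|\le d_\bp/2$, and for the smallest such $s$ it is $\cV_\bp[d_\bp/2]$.

\subsection{Chains of lattices}

A \emph{type} $\bk$ is a sequence of $\ell$ steps. Each step is marked \emph{up} or \emph{down} and has a size $k_i\ge0$. Put $|\bk|=\sum k_i$. Let $X=X_\bk$ be the variety of chains $L_0,L_1,\dots,L_\ell$ such that
\[
L_{i-1}\subset L_i\subset z^{-1}L_{i-1}\ \text{ for an up step},\qquad zL_{i-1}\subset L_i\subset L_{i-1}\ \text{ for a down step},
\]
and such that the quotient $Q_i$ of the larger of $L_{i-1},L_i$ by the smaller has dimension $k_i$. Put $V_i=L_i/zL_i$. The variety $X$ is a tower of Grassmann bundles of even dimension $d=\sum k_i(N-k_i)$. The map $\pi\colon X\to\Gr$ given by $L_\ell$ is semismall \cite[Section 4]{MV}. By \eqref{eq:dim}, this gives
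\begin{equation}\label{eq:semismall}
\operatorname{codim}\pi^{-1}(U_n)\ge d/2-n\nu.
\end{equation}
For a complex $\cG$ on an invariant open subset $X_1\subset X$ we set
\[
\DR_s(X_1,\cG)=(\pi|_{X_1})_*\bigl(\Omega_{X_1}^{s+d/2}\otimes\cG\bigr)[d/2].
\]

If $\bk$ is a single step of size $k$, then $X$ is a closed orbit and $\cO_{Z(X)}\otimes\Sch^\mu Q_1\langle d/2\rangle$ is a simple object. We call it $E_k(\mu)$ for a down step and $F_k(\mu)$ for an up step. For the empty type we similarly have $V(\mu)=\cO_\g\otimes\Sch^\mu V_0$. An \emph{ordered monomial} is a product
\[
M=V(\mu_{(0)})*F_{k_1}(\mu_{(1)})*\dots*F_{k_w}(\mu_{(w)})*E_{k_{w+1}}(\mu_{(w+1)})*\dots*E_{k_\ell}(\mu_{(\ell)}).
\]
It has a type $\bk$ in which all up steps come first.

\begin{lemma}\label{lem:monomial}\hfill
\begin{enumerate}
\item We have $\Phi_s(M)\cong\DR_s(X_\bk,\cG)$ and $\mathbb D\Phi_{-s}(M)\cong\DR_s(X_\bk,\cG^*)$, where $\cG=\Sch^{\mu_{(0)}}V_0\otimes\bigotimes_i\Sch^{\mu_{(i)}}Q_i$.
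\item Both duals of $V(\mu)$, $E_k(\mu)$, $F_k(\mu)$ are $V(-\mu)$, $F_k(-\mu)$, $E_k(-\mu)$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
The stack $Z(X)/\GL_N(O)$ is the shifted tangent bundle $T[-1]$ of $X/\GL_N(O)$. The latter is the fiber product of the one-step stacks over $B\GL_N(O)$, and $T[-1]$ commutes with fiber products. By base change, $M$ is therefore the pushforward of $\cO_{Z(X)}\otimes\cG\langle d/2\rangle$. Restricting the Koszul complex to $\xi=0$ gives the first formula. The second follows from duality for the proper map $\pi$ and the isomorphism $(\Omega^p)^*\otimes\Omega^d\cong\Omega^{d-p}$.

The relative dualizing complex of $Z(X)\to\g$ is $\Omega^d_X\otimes\det(T_X\langle1\rangle)=\cO\langle d\rangle$. So $\mathcal Hom(-,p_1^!\cO)$ sends $\cO_{Z(X)}\otimes\cG\langle d/2\rangle$ to $\cO_{Z(X)}\otimes\cG^*\langle d/2\rangle$. Exchanging the two lattices of a single step reverses its direction and preserves $Q_1$. This proves (2).
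\end{proof}

\subsection{Standard monomials}

Attach to a label the sequence
\[
\bigl(n,\,-\kappa,\,|\mu^0|,\,|\mu^1|,\,|\mu^{-1}|,\,|\mu^2|,\,\dots,\,|\mu^{-n}|\bigr),
\]
and write $\br\prec\bp$ if the sequence of $\br$ is lexicographically smaller than that of $\bp$. This order is well founded and independent of $N$.

\begin{lemma}\label{lem:standard}
For each label $\bp$ there is an object $M_\bp$, equal to a power of $q$ times an ordered monomial, both chosen independently of $N$, with the following property. It has $S_\bp$ as a composition factor once, and all its other composition factors have labels $\prec\bp$.
\end{lemma}

\begin{proof}
For $r\ge1$ let $k_r=\#\{i:\lambda_i\ge r\}$ and $k_{-r}=\#\{i:\lambda_i\le-r\}$. Consider
\[
M=V(\mu^0)*F_{k_{-1}}(\mu^{-1})*F_{k_{-2}}(\mu^{-2})*\cdots*E_{k_1}(\mu^1)*E_{k_2}(\mu^2)*\cdots.
\]
The dominant coweights of the steps add up to the dominant conjugate of $\lambda$. So $\pi$ has image $\overline{\Gr^\lambda}$ and is an isomorphism over $\Gr^\lambda$. A composition factor supported on the boundary has smaller level, or equal level and larger $\kappa$. By \eqref{eq:simple} and Lemma \ref{lem:monomial}, the remaining factors carry no power of $\tau$ and correspond to the composition factors of the bundle $\cG$ on $\Gr^\lambda$.

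List the integers in the order $0,1,-1,2,-2,\dots$. Up to a power of $q$ independent of $N$, the fiber of $\cG$ at $z^\lambda L_0$ is $\bigotimes_r\Sch^{\mu^r}(W_r\oplus W_r')$, where $W'_r$ is a sum of spaces $W_{r'}$ with $r'$ later than $r$. In the Gelfand--Tsetlin branching rule, the positive and negative parts of a weight can only shrink. Hence $\Sch^{\mu^r}(W_r\oplus W'_r)$ is the sum of one copy of $\Sch^{\mu^r}W_r$ and of terms $\Sch^{\mu'}W_r\otimes\Sch^{\mu''}W'_r$ with $|\mu'|<|\mu^r|$.

Choosing the first summand for every $r$ gives $\cV_\bp$. For any other choice, consider the earliest $r$ at which a different summand is chosen. The resulting labels agree with $\bp$ before $r$ and have a weight of smaller size at $r$. So they are $\prec\bp$.
\end{proof}

\subsection{Difference operators}

We make $K_0(\KP_N)$ an $R$-algebra by letting $\tau$ act as $-t^{-1}$. Let $T_i$ be the substitution $x_i\mapsto qx_i$. For $I\subset\{1,\dots,N\}$ with $k$ elements put $T_I=\prod_{i\in I}T_i$ and
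\[
a_I(t)=t^{-k(N-k)/2}\prod_{i\in I,\ j\notin I}\frac{tx_i-x_j}{x_i-x_j}.
\]
For a symmetric Laurent polynomial $f$ in $k$ variables put
\[
D_k^+[f]=\sum_{|I|=k}f(x_I)\,a_I(t)\,T_I,\qquad D_k^-[f]=\sum_{|I|=k}f(q^{-1}x_I)\,a_I(t^{-1})\,T_I^{-1}.
\]
The next lemma is the usual localization of a Coulomb branch (compare \cite{BFN}).

\begin{lemma}\label{lem:diff}
The algebra $K_0(\KP_N)$ acts on $R[x_1^{\pm1},\dots,x_N^{\pm1}]^{S_N}$ by $q$-difference operators whose coefficients are Laurent polynomials in $t$. The operators $[S_\bp]$ are linearly independent over $\K$, and they remain independent over $\Q(q)$ at $t=q$. If $s_\mu$ is the character of $\Sch^\mu$, then
\[
[V(\mu)]=s_\mu(x),\qquad[E_k(\mu)]=D_k^+[s_\mu],\qquad[F_k(\mu)]=D_k^-[s_\mu].
\]
\end{lemma}

\begin{proof}
The ring in question is the equivariant $K$-theory of $\g$, and $A$ acts on it by $p_{1*}(A\otimes p_2^*-)$. Restricting to $\xi=0$, we get
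\[
[A]\cdot f=\sum_s(-t)^{-s}\chi\bigl(\Gr,\Phi_s(A)\otimes f(L/zL)\bigr).
\]
At the fixed point $z^\lambda L_0$, the space $L/zL$ has weights $q^{\lambda_i}x_i$. By torus localization, $[A]$ is a combination of the operators $T^\lambda$ indexed by the fixed points in the support of $A$.

By \eqref{eq:simple}, the coefficient of $T^\lambda$ in $[S_\bp]$ is the character of the fiber of $\cV_\bp$ times $t^{d_\bp/2}\prod_\gamma(1-t^{-1}\gamma)/(1-\gamma)$. Here $\gamma$ runs over the cotangent weights of $\Gr^\lambda$, which have the form $q^mx_j/x_i$ with $i\ne j$. This factor is nonzero, also at $t=q$. Linear independence follows by considering a maximal orbit in a linear relation. For closed orbits the same formula gives the stated operators.
\end{proof}

We identify classes in $K_0(\KP_N)$ with these operators.

\section{The elliptic Hall algebra}\label{sec:EHA}

\subsection{The definition}

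We take the parameters of \cite{BS} to be $\sigma=q^{-1}$ and $\bar\sigma=t$, and put $\alpha_r=(1-q^{-r})(1-t^r)(1-q^rt^{-r})/r$. The $\K$-algebra $\E$ is generated by the $u_\bx$, for $\bx\in\Z^2\setminus\{0\}$, with two families of relations.
\begin{itemize}
\item If $\bx$ and $\by$ are proportional, then $[u_\bx,u_\by]=0$.
\item If they are not, $\bx$ is primitive, and no lattice point is interior to the triangle $0,\bx,\bx+\by$, then $[u_\by,u_\bx]=\operatorname{sgn}\det(\bx\,\by)\,\theta_{\bx+\by}/\alpha_1$.
\end{itemize}
Here $\sum_{j\ge0}\theta_{j\bx}y^j=\exp\bigl(\sum_{r\ge1}\alpha_ru_{r\bx}y^r\bigr)$ for primitive $\bx$. The group $\SL_2(\Z)$ acts on $\E$ by permuting the generators. A special case of the relations is
\begin{equation}\label{eq:dress}
[u_{m,0},u_{m',\epsilon}]=\pm u_{m+m',\epsilon},\qquad\epsilon=\pm1,\quad m\ne0.
\end{equation}

\begin{proposition}[\cite{BS}, {\cite[Proposition 1.1]{SV13}}]\label{prop:span}
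Each of the following sets spans $\E$.
\begin{enumerate}
\item The products $\prod_{\bx\in\bp}u_\bx$, one for each label $\bp$, with factors ordered by argument.
\item The products $h\,u_{m_1,-1}\cdots u_{m_b,-1}\,u_{m'_1,1}\cdots u_{m'_a,1}$, where $h$ is a monomial in the $u_{m,0}$.
\end{enumerate}
\end{proposition}

Part (2) is the triangular decomposition, rotated by a quarter turn, with the middle factor moved to the left by \eqref{eq:dress}.

\subsection{Double affine Hecke algebras}

Let $\ddot H_N$ be the double affine Hecke algebra of $\GL_N$ over $\K(t^{1/2})$. Let $X_i$ and $Y_i$ be its two commuting families of generators and $\mathsf e$ its symmetrizer. Cherednik's automorphisms induce an action of $\SL_2(\Z)$ on $\mathsf e\ddot H_N\mathsf e$. In this section and in Section \ref{sec:skein}, $p_m$ is the $m$th power sum.

\begin{theorem}[{\cite[Section 2.2 and Theorem 3.1]{SV11}}]
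There is an $\SL_2(\Z)$-equivariant homomorphism $\E\to\mathsf e\ddot H_N\mathsf e$ which, for $r>0$ and $\bx=(0,r)$, $(0,-r)$, $(r,0)$, $(-r,0)$, sends $(q^r-1)u_\bx$ to
\[
\mathsf e\,p_r(Y),\qquad q^r\mathsf e\,p_{-r}(Y),\qquad q^r\mathsf e\,p_r(X),\qquad\mathsf e\,p_{-r}(X)
\]
respectively.
\end{theorem}

Let $\psi_N(a)$ be the operator by which $a\in\E$ acts on symmetric Laurent polynomials in the polynomial representation. In this representation $X_i$ acts as $x_i$, and the elementary symmetric function $e_k(Y^{\pm1})$ acts as the Macdonald operator $D_k^\pm[1]$ \cite{Mac}.

\begin{lemma}\label{lem:lift}\hfill
\begin{enumerate}
\item If $a\in\E$ is nonzero, then $\psi_N(a)\ne0$ for all large $N$.
\item For each ordered monomial $M$ there is a unique element of $\E$, its \emph{lift}, which $\psi_N$ sends to $[M]$ for all large $N$. The lifts span $\E$.
\end{enumerate}
\end{lemma}

\begin{proof}
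(1) The symmetrizer, Cherednik's automorphisms and the polynomial representation are regular at $t^{1/2}=1$. At this point $Y_i$ acts as $T_i$, and the two generating automorphisms become $X_i\mapsto X_iY_i$ and $Y_i\mapsto Y_iX_i$. So $\psi_N(u_{m,n})$ specializes to a nonzero multiple of $\sum_ix_i^mT_i^n$.

Expand $a$ in the products of Proposition \ref{prop:span}(1). After rescaling $a$, the coefficients are regular at $t=1$ and do not all vanish there. Let $\ell$ be the largest number of factors in a product that survives, and let $N\ge\ell$. Only products with $\ell$ factors contribute terms involving $\ell$ distinct indices $i$, and different labels contribute different such terms. So the specialization of $\psi_N(a)$ is nonzero.

(2) Uniqueness follows from (1). The sequences of operators that have a lift form a $\K$-algebra. It contains the $p_m(x)$, and by Newton's formulas it contains $D_k^\pm[1]$. Since
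\begin{equation}\label{eq:comm}
\bigl[D_k^\pm[f],\,p_m(x)\bigr]=\pm(q^m-1)\,D_k^\pm[p_mf],
\end{equation}
it contains every $D_k^\pm[f]$. For large $N$, the characters $s_\mu(x)$ and the products of power sums are linear combinations of each other, with coefficients independent of $N$ \cite{Koi}. So lifts exist by Lemma \ref{lem:diff}.

By \eqref{eq:dress} and \eqref{eq:comm}, the element $u_{m,\pm1}$ is a nonzero multiple of the lift of $D_1^\pm[x^m]$. The lifts therefore span $\E$ by Proposition \ref{prop:span}(2).
\end{proof}

\section{Local cohomology in large rank}\label{sec:local}

A \emph{family} is a choice of an object for each large odd $N$, and assertions about families are made only for large $N$. The word \emph{fixed} means independent of $N$.

A family in $\KP_N$ is \emph{bounded} if its composition factors, counted with multiplicity, are taken from a fixed finite multiset of objects $q^i\tau^jS_\bp$. We use the same word for perverse sheaves on $\Gr\setminus Y_{n-1}$ supported on $U_n$, with the $q^i\IC_\bp$ as simple objects. A family of complexes is bounded if its perverse cohomology sheaves are bounded and vanish outside a fixed range of degrees.

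\subsection{A single level}

For a lattice $L$ put $L^-=L_0\cap L$ and $L^+=L_0+L$. The reduced variety $U_n$ is the disjoint union, over $a+b=n$, of the varieties $U=U_{a,b}$ on which $\dim L_0/L^-=a$ and $\dim L/L^-=b$. Let $\Nil_a$ be the nilpotent cone of $\mathfrak{gl}_a$. The action of $z$ on the two quotients defines a map
\[
f\colon U\to\cX=[\Nil_a/\GL_a]\times[\Nil_b/\GL_b].
\]
It is $\GL_N(O)$-invariant and intertwines loop rotation with scaling.

The map $f$ is smooth. Indeed, a sublattice $L^-\subset L_0$ together with a basis of $L_0/L^-$ is the same as a nilpotent matrix and $N$ vectors that generate $\C^a$ under it. These data form an open subset of $\Nil_a\times(\C^a)^N$. By duality, lattices containing a given lattice have the same description. The pairs $L_0\supset L^-\subset L$ form a twisted product of these two spaces, and $U$ is open in it.

\begin{lemma}\label{lem:level}
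Let $\mathcal K$ be a fixed $\C^\times$-equivariant bounded coherent complex on $\cX$, and let $\mathcal W$ be a fixed tensor product of copies of $V_0$ and $V_0^*$. Then the family $\mathcal W\otimes f^*\mathcal K[n\nu]$ is bounded.
\end{lemma}

\begin{proof}
Let $\cB_r$ be the class of bounded families of complexes on $U$ whose composition factors all satisfy $|\mu^0|\le r$. It is closed under cones, shifts and direct summands.

For $N\ge n$, the orbits in $U$ are exactly the preimages of the points of $\cX$. The group $\prod_{r\ne0}\GL(W_r)\times\C^\times$ is a Levi factor of the corresponding stabilizer on $\cX/\C^\times$. Give $\cX$ the perversity equal to half the codimension. Since $f$ is smooth, $f^*[n\nu]$ is t-exact and commutes with $\IC$. It therefore gives a fixed bijection between the simple perverse sheaves on $\cX$ and the $q^i\IC_\bp$ on $U$ with $\mu^0=\emptyset$.

It follows that $f^*\mathcal K[n\nu]\in\cB_0$. The bundle $Q=L^+/L^-=L_0/L^-\oplus L/L^-$ is pulled back from $\cX$, so $\cB_0$ is stable under tensoring with $Q$ and $Q^*$.

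Put $V^\pm=L^\pm/zL^\pm$, and suppose that $\cB_r$ is stable under tensoring with $Q$ and $Q^*$. We claim:
\begin{enumerate}
\item[(a)] tensoring with $V^+$ or its dual sends $\cB_r$ to $\cB_{r+1}$;
\item[(b)] $\cB_{r+1}$ is stable under tensoring with $Q$ and $Q^*$.
\end{enumerate}
It suffices to check both claims on simple objects.

Let $\IC_\bp\in\cB_r$, and consider the map $\IC_\bp\otimes V^-\to\IC_\bp\otimes V^+$. The cone of $V^-\to V^+$ is the cone of $z\colon qQ\to Q$. So the kernel and cokernel of our map lie in $\cB_r$. Its source and target have no subobject or quotient on the boundary of $\Gr^\lambda$, and hence neither does its image. At $z^\lambda L_0$ the image of $V^-\to V^+$ is $W_0$. The image of our map is thus $\IC(\cV_\bp\otimes W_0)$. By Pieri's rule, this is a fixed finite direct sum of simple objects in $\cB_{r+1}$. The dual map $(V^+)^*\to(V^-)^*$ is treated in the same way, with $W_0^*$ in place of $W_0$. This proves (a).

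By Pieri's rule again, each $\IC_\br$ with $|\mu^0|=r+1$ occurs in one of these images. It is therefore a subquotient of $\IC_\bp\otimes V^+$ or of $\IC_\bp\otimes(V^+)^*$ for some $\IC_\bp\in\cB_r$. In the first case $\IC_\br\otimes Q$ is a subquotient of $(\IC_\bp\otimes Q)\otimes V^+$, which lies in $\cB_{r+1}$ by (a). The other cases are identical. This proves (b).

By induction, (a) and (b) hold for all $r$. The cone of $V_0\to V^+$ is built from two copies of $L^+/L_0$, which is a summand of $Q$. So tensoring with $V_0$ or $V_0^*$ preserves boundedness, and the lemma follows.
\end{proof}

\subsection{Tame families}

Let $\cF$ be a bounded below quasi-coherent complex on a finite type invariant closed subscheme of $\Gr$, viewed on $\Gr$ by pushforward. Write $\Gamma_n\cF$ for the local cohomology complex of $\cF|_{\Gr\setminus Y_{n-1}}$ with supports in $U_n$. It need not be coherent, so we explain what we mean by its perverse cohomology.

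Let $\mathcal D_n$ be the dg category of bounded coherent complexes on $\Gr\setminus Y_{n-1}$ that are set-theoretically supported on $U_n$. The functor $\mathrm{RHom}(-,\cF)=\mathrm{RHom}(-,\Gamma_n\cF)$ is an object of the ind-completion of $\mathcal D_n$. The perverse t-structure extends to the ind-completion \cite[Lemma C.2.4.3]{Lur}. An object lies in degrees $>i$ exactly when it receives no nonzero map from ${}^p\mathcal D_n^{\le i}$, and objects of the heart are unions of finite length objects.

Let $h_n^i(\cF)$ be the $i$th cohomology of the object just defined. Let $[h_n^i(\cF)]$ be its vector of Jordan--H\"older multiplicities, with entries in $\N\cup\{\infty\}$. The functors $h_n^i$ send triangles to long exact sequences and have the following properties.
\begin{enumerate}
\item[(H1)] If $\cF$ is perverse coherent, then $h_n^i(\cF)=0$ for $i<0$.
\item[(H2)] If $\cF|_{\Gr\setminus Y_{n-1}}$ lies in $\mathcal D_n$, then $h_n^i(\cF)$ is its usual perverse cohomology.
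\item[(H3)] If $\Gamma_n\cF$ lies in ordinary cohomological degrees $>i+n^2-n\nu$, then $h_n^i(\cF)=0$.
\end{enumerate}
The first two are immediate from the definition. The third holds because, by \eqref{eq:dim}, objects of ${}^p\mathcal D_n^{\le i}$ lie in ordinary degrees $\le i+n^2-n\nu$.

\begin{definition}
A family of sequences $(\cF_s)_{s\in\Z}$ of complexes is \emph{tame} if the following hold for each fixed $n\ge0$ and $i\in\Z$.
\begin{enumerate}
\item[(T1)] There is a fixed $C$ such that $h_n^i(\cF_s)=0$ whenever $|s|>n\nu+C$.
\item[(T2)] For each fixed $e\in\Z$, the family $h_n^i(\cF_{e-n\nu})$ is bounded.
\end{enumerate}
\end{definition}

We ask nothing about the middle of the range of $s$. By \eqref{eq:simple}, the two ends of the range are enough to recognize a simple object of level $n$. Tameness is preserved by cones and direct summands, and by fixed shifts of the cohomological degree, of $s$, or of the loop weight.

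\subsection{Tautological complexes}

Fix a type $\bk$. Let $a$ and $b$ be the total sizes of its down steps and its up steps. Define an open subset of $X=X_\bk$ by
\[
X^\circ=\{L_\bullet:\ \dim(L_0+L_1+\dots+L_\ell)/L_0=b\}.
\]
The condition says that each up step enlarges the sum of the preceding lattices as much as possible. If all up steps come first, then $X^\circ=X$.

A \emph{tensor bundle} is a fixed tensor product of copies of $q$, $V_0$, the $Q_i$, and their duals. A family of complexes on $X^\circ$ is \emph{tautological} if it is obtained from a fixed finite list of tensor bundles by a bounded number of shifts $[\pm1]$, cones and direct summands.

This class is closed under tensor products and duals. It contains the $V_i$, since $V_{i-1}$ and $V_i$ differ by the cone of $z\colon qQ_i\to Q_i$. It contains $T_X$, which is filtered by the bundles $\Hom(L_i/zL_{i-1},Q_i)$ for down steps and $\Hom(Q_i,z^{-1}L_{i-1}/L_i)$ for up steps. Hence it contains $\Omega_X^p$ for each fixed $p$.

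The main result of this section is the following.

\begin{proposition}\label{prop:tame}
If $\cG$ is tautological, then $(\DR_s(X^\circ,\cG))_s$ is tame.
\end{proposition}

We need one consequence of Bott's theorem.

\begin{lemma}\label{lem:bott}
Fix $c\ge1$ and $j,\beta,\beta'\ge0$. Let $H$ be a vector space with $\dim H>c+j$, and let $J$ be the tautological bundle on the Grassmannian of $c$-planes in $H$. Let $\cA$ be an equivariant summand of $\Omega^{\otimes m}\otimes J^{\otimes\beta}\otimes(J^*)^{\otimes\beta'}$.
\begin{enumerate}
\item If $m>c(j+1)+\beta'$, then $\cA$ has no cohomology in degrees $\le j$.
\item For fixed $m$, the cohomology of $\cA$ is a sum of representations $\Sch^\mu H$ with $|\mu|\le2m+\beta+\beta'$. Their number is bounded independently of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Omega=(H/J)^*\otimes J$. An irreducible summand of $\cA$ is given by highest weights $\gamma$ for $H/J$ and $\alpha$ for $J$. All $\gamma_i$ are $\le0$, and $\sum\alpha_i=m+\beta-\beta'$. By Bott's theorem \cite[Corollary 4.1.9]{Wey}, its cohomology is either zero or irreducible. In the second case, the degree is the number of pairs of entries that are in increasing order in the sequence $(\gamma,\alpha)+(\dim H,\dots,2,1)$.

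In case (1) we have $\alpha_1\ge j+2$. So the entry coming from $\alpha_1$ exceeds each of the $j+1$ entries before it, which proves (1).

For (2), the number of irreducible summands of $\cA$ is bounded. Bott's algorithm repeatedly replaces adjacent entries $(y,y')$ of $(\gamma,\alpha)$ with $y<y'$ by $(y'-1,y+1)$. This does not increase the sum of the absolute values.
\end{proof}

\subsection{Moving an up step past a down step}

\begin{proof}[Proof of Proposition \ref{prop:tame}]
We use induction on the number of pairs consisting of an up step and a later down step.

\smallskip\noindent\textbf{Step 1: the base case.}
Suppose that all down steps come first, and put $n=a+b$. Then $X^\circ=\pi^{-1}(U_{a,b})$. So $\Gamma_{n'}\DR_s(X^\circ,\cG)=0$ for $n'\ne n$. The difference $d/2-n\nu$ is fixed, and $\DR_s=0$ for $|s|>d/2$. This gives (T1).

For $s=e-n\nu$ the exponent $s+d/2$ is fixed, so $\Omega^{s+d/2}\otimes\cG$ is tautological. To prove (T2) it therefore suffices to show that $\pi_*\cG_1[n\nu]$ is bounded on $U_{a,b}$ for each tensor bundle $\cG_1$.

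Let $\widetilde\cX\to\cX$ parametrize flags of the given type in the two modules, with graded pieces killed by $z$. This map is proper and independent of $N$. We have $X^\circ=U_{a,b}\times_\cX\widetilde\cX$, and the $Q_i$ come from $\widetilde\cX$. By flat base change, $\pi_*\cG_1$ has the form $\mathcal W\otimes f^*\mathcal K$, and Lemma \ref{lem:level} applies.

\smallskip\noindent\textbf{Step 2: strata.}
Now suppose that the chains contain an up step of size $k$ followed by a down step of size $l$:
\[
L_{w-1}\subset L_w\supset L_{w+1}.
\]
We may assume that $\cG$ is a tensor bundle. For the rest of the proof put $L^-=L_{w-1}\cap L_{w+1}$ and $L^+=L_{w-1}+L_{w+1}$. Stratify $X$ by the number $c=\dim L_w/L^+$, where $0\le c\le\min(k,l)$.

Once $L_0,\dots,L_w$ are chosen, $c$ records the relative position of the variable subspace $L_{w+1}/zL_w$ of $V_w$ and the given subspace $L_{w-1}/zL_w$. So each stratum is smooth, with normal bundle
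\[
\cN=\Hom(L^-/zL_w,\ L_w/L^+).
\]

Fix $c$. Let $X'$ be the chain variety in which our two steps are replaced by a down step of size $l-c$ followed by an up step of size $k-c$. We mark its data with primes. The induction hypothesis applies to $X'$. Replacing $L_w$ by $L^-$ defines a map $\rho$ from the stratum to $X'$, with $\pi=\pi'\rho$. Let $D=\rho^{-1}(X'^\circ)$.

On $X'^\circ$ the $w$th lattice is automatically the intersection of its two neighbors. To recover $L_w$ we choose any lattice with $L^+\subset L_w\subset z^{-1}L^-$ and $\dim L_w/L^+=c$. Thus $\rho\colon D\to X'^\circ$ is the bundle of $c$-planes $J=L_w/L^+$ in
\[
H=z^{-1}L^-/L^+.
\]
The bundle $H$ has rank $N-k-l+2c$. It is tautological, being the quotient of $q^{-1}V'_w$ by $Q'_w\oplus Q'_{w+1}$. Multiplication by $z$ identifies $H/J$ with $L^-/zL_w$, up to a loop weight. Writing $g$ for the relative dimension of $\rho$, we get
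\begin{equation}\label{eq:normal}
\cN\cong q^{-1}\Omega_\rho,\qquad d=d'+2g.
\end{equation}

Let $\Sigma'$ be the sum of the lattices in the chain $\rho(L_\bullet)$. It contains $L^+$, and $\dim\Sigma'/L_0\le b-c$. The sum of the lattices in $L_\bullet$ is $\Sigma'+L_w$. So $X^\circ$ meets the stratum in the open subset $D^\circ\subset D$ where $L_w\cap\Sigma'=L^+$.

The complement $B=D\setminus D^\circ$ is the locus where $J$ meets $(\Sigma'\cap z^{-1}L^-)/L^+$ nontrivially. This subspace of $H$ has dimension at most $|\bk|$. Hence $B$ has codimension at least $N-3|\bk|$ in every fiber of $\rho$. For $c=0$, the map $\rho$ is an isomorphism and $B$ is empty.

\smallskip\noindent\textbf{Step 3: filtrations.}
The stratification gives a finite filtration of $\DR_s(X^\circ,\cG)$. By \eqref{eq:normal}, its subquotients are
\[
\pi_*\,\mathcal H^g_{D^\circ}\bigl(\Omega_X^{s+d/2}\otimes\cG\bigr)[d'/2],
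\]
one for each $c$. The local cohomology sheaf $\mathcal H^g_{D^\circ}$ has an exhaustive increasing filtration by order of pole. Its subquotients are
\[
\Sym^m\cN\otimes\det\cN\otimes\bigl(\Omega_X^{s+d/2}\otimes\cG\bigr)|_{D^\circ},\qquad m\ge0.
\]

We refine this filtration in two ways. First, $\Omega_X|_D$ is filtered by $\cN^*$, $\rho^*\Omega_{X'}$ and $\Omega_\rho$, and we have $\det\cN\otimes\Lambda^{g-r}\cN^*\cong\Lambda^r\cN$. Second, $Q_w$ and $Q_{w+1}$ are extensions of $J$ by $\rho^*Q'_{w+1}$ and $\rho^*Q'_w$ respectively. So $\cG|_D$ is filtered by a fixed list of bundles $\rho^*\cG'\otimes J^{\otimes\beta}\otimes(J^*)^{\otimes\beta'}$, where each $\cG'$ is a tensor bundle on $X'$.

We conclude that $\DR_s(X^\circ,\cG)$ is built, by extensions and increasing unions, from the complexes
\begin{equation}\label{eq:piece}
(\pi|_{D^\circ})_*\Bigl(\rho^*\bigl(\Omega_{X'}^{s+r-r'+d'/2}\otimes\cG'\bigr)\otimes\cA\Bigr)[d'/2],
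\end{equation}
where
\[
\cA=\Sym^m\cN\otimes\Lambda^r\cN\otimes\Lambda^{r'}\Omega_\rho\otimes J^{\otimes\beta}\otimes(J^*)^{\otimes\beta'}.
\]
Here $(c,\cG',\beta,\beta')$ runs over a fixed finite list, and $m,r,r'\ge0$.

\smallskip\noindent\textbf{Step 4: only finitely many terms matter.}
Fix $n$ and $i$, and let $j=\max(0,i+n^2)$. Call a complex $\cF$ \emph{negligible} if $\Gamma_n\cF$ lies in degrees $>j-n\nu$. Such complexes have $h_n^i=0$ by (H3). They are closed under extensions. They are also closed under the unions of Step 3, because higher direct images and local cohomology commute with filtered colimits of sheaves.

On a smooth variety, the local cohomology of a vector bundle vanishes in degrees below the codimension of the support. By \eqref{eq:semismall} and Step 2, the set $B\cap\pi^{-1}(U_n)$ has codimension at least $d'/2-n\nu+N-3|\bk|$ in $D$. Suppose that $N>3|\bk|+j+1$. Then the restriction map to \eqref{eq:piece} from its analogue on $D$ has negligible cone, for all $s,m,r,r'$. By the projection formula, that analogue is
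\[
\DR_{s+r-r'}(X'^\circ,\ \cG'\otimes\rho_*\cA).
\]

The sheaves $R^v\rho_*\cA$ are vector bundles. By \eqref{eq:semismall}, those with $v>j$ give negligible contributions. By \eqref{eq:normal}, the bundle $q^{m+r}\cA$ is a summand of $\Omega_\rho^{\otimes(m+r+r')}\otimes J^{\otimes\beta}\otimes(J^*)^{\otimes\beta'}$. So for $c\ge1$ and large $N$, Lemma \ref{lem:bott} shows that the $R^v\rho_*\cA$ with $v\le j$ vanish unless $m+r+r'$ is below a fixed bound. It also shows that the remaining ones are tautological. For $c=0$ the only nonzero term has $\cA=\cO$.

For all large $N$ and all $s$ we therefore have
\[
\bigl[h_n^i\DR_s(X^\circ,\cG)\bigr]\ \le\ \sum\bigl[h_n^{i-v}\DR_{s+r-r'}(X'^\circ,\ \cG'\otimes R^v\rho_*\cA)\bigr].
\]
The sum is over a finite set that depends on neither $N$ nor $s$. Each term satisfies (T1) and (T2) by induction, and hence so does the left side.
\end{proof}

\section{An isomorphism between the elliptic Hall algebra and $K_0(\cC)$}\label{sec:iso}

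\subsection{Bounding composition factors}

Call a family $A$ of objects of $\KP_N$ \emph{tame} if both $(\Phi_sA)_s$ and $(\mathbb D\Phi_{-s}A)_s$ are tame. If two terms of a short exact sequence are tame, then so is the third. Call a label $\bp$ tame if the family $S_\bp$ is. A bounded family whose composition factors have tame labels is tame, because the multiplicities $[h_n^i]$ are subadditive.

Ordered monomials are tame, by Lemma \ref{lem:monomial} and Proposition \ref{prop:tame}.

\begin{lemma}\label{lem:key}
Let $M$ be an ordered monomial, and let $A$ be a family of subobjects of $M$ or a family of quotients of $M$. If all composition factors of $A$ have tame labels, then $A$ is bounded.
\end{lemma}

\begin{proof}
Suppose first that $A\subset M$. We show by descending induction on $n$ that the factors of level $n$ form a bounded family. There are none when $n>|\bk|$, where $\bk$ is the type of $M$.

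A composition series of $A$ gives a spectral sequence converging to $h_n^\bullet(\Phi_sA)$. In total degree $i$, its first page is the sum of the $h_n^i(\Phi_sS)$ over the composition factors $S$. By (H1) there is nothing in negative degrees. So a part of the degree $0$ term either survives or cancels against a part of the degree $1$ term. This gives
\[
\sum_S[h_n^0(\Phi_sS)]\le[h_n^0(\Phi_sA)]+\sum_S[h_n^1(\Phi_sS)].
\]
By (H1) we also have $h_n^0(\Phi_sA)\subset h_n^0(\Phi_sM)$. By (H2), $h_n^1(\Phi_sS)=0$ when $S$ has level at most $n$. Hence
\begin{equation}\label{eq:key}
\sum_{S\text{ of level }n}\bigl[\Phi_sS|_{\Gr\setminus Y_{n-1}}\bigr]\ \le\ [h_n^0(\Phi_sM)]+\sum_{S\text{ of level }>n}[h_n^1(\Phi_sS)].
\end{equation}

By induction, the factors of level $>n$ come from a fixed finite multiset of tame objects. So the right side of \eqref{eq:key} vanishes for $|s|>n\nu+C$, for some fixed $C$. It is also bounded for $s=e-n\nu$ with $e$ fixed.

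Let $S=q^i\tau^jS_\bp$ be a factor of level $n$. By \eqref{eq:dim} and \eqref{eq:simple}, it contributes to the left side for both values $s=j\pm(n\nu-\kappa)$. So $|j|\le C+n^2$. For $s=j+\kappa-n\nu$ it contributes a copy of $q^i\IC_\bp$. The number $e=j+\kappa$ lies in a fixed finite range. Applying \eqref{eq:key} for these finitely many $e$ bounds the possible pairs $(i,\bp)$ and the number of factors. This completes the induction.

If $A$ is a quotient of $M$, then $\mathbb D\Phi_{-s}A\subset\mathbb D\Phi_{-s}M$. The restriction of $\mathbb D\Phi_{-s}(\tau^jS_\bp)$ to $\Gr^\lambda$ is $\Omega^{s+j+d_\bp/2}\otimes\cV_\bp^*[d_\bp/2]$. So the same argument applies with $\mathbb D\Phi_{-s}$ in place of $\Phi_s$.
\end{proof}

\begin{proposition}\label{prop:bounded}
Every label is tame, and every ordered monomial is bounded.
\end{proposition}

\begin{proof}
Suppose that all labels $\prec\bp$ are tame. For each $N$ choose $M'\subset M''\subset M_\bp$ with $M''/M'\cong S_\bp$. By Lemma \ref{lem:standard}, all composition factors of $M'$ and of $M_\bp/M''$ have labels $\prec\bp$. By Lemma \ref{lem:key} these two families are bounded, and hence they are tame. Since $M_\bp$ is tame, so is $S_\bp$.

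The order $\prec$ is well founded, so all labels are tame. Now apply Lemma \ref{lem:key} with $A=M$.
\end{proof}

Let $m_\bp\in\E$ be the lift of $M_\bp$, and let $\E_R$ be the $R$-span of the $m_\bp$.

\begin{corollary}\label{cor:finite}
For each label $\bp$ there is a finite set $B_\bp\subset\E_R$ such that $[S_\bp]\in\psi_N(B_\bp)$ for all large odd $N$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:standard} we have $[S_\bp]=\psi_N(m_\bp)-\sum_{\br\prec\bp}c_\br[S_\br]$ with $c_\br\in R$. The finitely supported tuple $(c_\br)$ may depend on $N$, but by Proposition \ref{prop:bounded} it takes only finitely many values. The claim follows by induction along $\prec$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
For large $N$ we have $[S_\bp*S_{\bp'}]=\psi_N(a)$ for some $a$ in the finite set $B_\bp B_{\bp'}$. By Lemma \ref{lem:lift}, each such $a$ is a fixed $\K$-linear combination of lifts of ordered monomials. By Proposition \ref{prop:bounded}, each of these monomials has only finitely many possible expansions in the classes $[S_\br]$ as $N$ varies. So the same is true of $S_\bp*S_{\bp'}$. The classes $[S_\br]$ are linearly independent over $\K$, so the expansion determines the composition factors.
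\end{proof}

\subsection{The isomorphism}

The objects of $\prod_\fU\KP_N$ are sequences $(A_N)$. Its morphisms are sequences of morphisms, taken modulo equality for $\fU$-almost all $N$. Kernels, cokernels, convolutions and duals are formed termwise, so this is a rigid monoidal abelian category. It is linear over the ultrapower of $\C$, which is a field abstractly isomorphic to $\C$. Recall that $\cC$ is the full subcategory of bounded families.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The subcategory $\cC$ is closed under subquotients and extensions. A bounded family has only finitely many possible lists of factors in a composition series, so one list occurs for almost all $N$. Hence objects of $\cC$ have finite length, and the simple objects are the pairwise non-isomorphic families $q^i\tau^jS_\bp$. In particular, $K_0(\cC)$ is a free $R$-module on the $[S_\bp]$.

Convolution is exact, so Theorem \ref{thm:bound} shows that $\cC$ is closed under it. By Lemma \ref{lem:monomial}(2), the duals of $M_\bp$ are products of objects of $\cC$, so they lie in $\cC$. The duality functors are exact, and $S_\bp$ is a subquotient of $M_\bp$. Therefore $\cC$ is rigid.

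By Corollary \ref{cor:finite}, there is an element $b_\bp\in B_\bp$ with $\psi_N(b_\bp)=[S_\bp]$ for almost all $N$. Define an $R$-linear map
\[
\varphi\colon K_0(\cC)\to\E,\qquad[S_\bp]\mapsto b_\bp.
\]
For every $A\in\cC$ we then have $\psi_N(\varphi[A])=[A_N]$ for almost all $N$. By Lemma \ref{lem:lift}(1), this property characterizes $\varphi[A]$. So $\varphi$ is an algebra homomorphism, and it sends each ordered monomial to its lift.

The $b_\bp$ are linearly independent over $\K$ by Lemma \ref{lem:diff}, and they span $\E$ by Lemma \ref{lem:lift}(2). Hence $\varphi\otimes\K$ is an isomorphism.

Property (1) holds because the structure constants count composition factors and $\tau$ acts as $-t^{-1}$. Property (2) is the definition of $b_\bp$. For (3), the image of $\varphi$ contains every $m_\bp$ and is spanned by the elements $b_\bp\in\E_R$, so it equals $\E_R$. Neither $\E_R$ nor the finite sets $B_\bp$ depend on $\fU$.
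\end{proof}

\begin{example}
Let $V=S_{\{(1,0)\}}$, let $E^m=S_{\{(m,1)\}}$, and let $S=S_{\{(1,0),(m,1)\}}$. Then $\varphi[V]$ and $\varphi[E^m]$ are nonzero multiples of $u_{1,0}$ and $u_{m,1}$. On the variety of one down step of size $1$ there are exact sequences
\[
0\to L_1/zL_0\to V_0\to Q_1\to0,\qquad0\to qQ_1\to V_1\to L_1/zL_0\to0.
\]
Tensoring with $Q_1^{\otimes m}$ gives exact sequences in $\cC$:
\[
0\to S\to V*E^m\to E^{m+1}\to0,\qquad0\to qE^{m+1}\to E^m*V\to S\to0.
\]
They lift the relation $[u_{m,1},u_{1,0}]=u_{m+1,1}$.
\end{example}

\section{The skein algebra of the torus}\label{sec:skein}

Let $\mathbb W$ be the $\Q(q^{1/2})$-algebra with the presentation \eqref{eq:skein}, where the right side is read as $0$ if $\bx+\by=0$. Let $\mathbb E=K_0(\cC)\otimes_R\Q(q^{1/2})$, with $t$ acting as $q$. We embed both algebras in the ultraproduct of the algebras of $q$-difference operators and compare their images.

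\begin{proof}[Proof of Corollary \ref{cor:skein}]
The operators $w_{m,n}=q^{mn/2}\sum_ix_i^mT_i^n$ satisfy \eqref{eq:skein}. Ordered products of generators span $\mathbb W$, so the argument of Lemma \ref{lem:lift}(1) shows that $\mathbb W$ embeds in the ultraproduct.

The algebra $\mathbb E$ embeds by Lemma \ref{lem:diff}. We conjugate this embedding by
\[
\Delta=(x_1\cdots x_N)^{-\nu}\prod_{i<j}(x_i-x_j).
\]
A direct computation gives $\Delta^{-1}T_I^{\pm1}\Delta=a_I(q^{\pm1})T_I^{\pm1}$. At $t=q$ we therefore have
\[
\Delta D_k^+[f]\Delta^{-1}=\sum_{|I|=k}f(x_I)\,T_I,\qquad\Delta D_k^-[f]\Delta^{-1}=\sum_{|I|=k}f(q^{-1}x_I)\,T_I^{-1}.
\]

The classes $[M_\bp]$ span $K_0(\cC)$ over $R$. So these operators and the $s_\mu(x)$ generate the image of $\mathbb E$. The $s_\mu(x)$ generate the same algebra as the $w_{m,0}=p_m(x)$. For $f=1$ the displayed operators are fixed polynomials in the $w_{0,n}$, by Newton's formulas. General $f$ is then reached by \eqref{eq:comm}. Hence the image of $\mathbb E$ lies in that of $\mathbb W$.

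Conversely, the image of $\mathbb E$ contains all $w_{m,0}$ and $w_{m,\pm1}$. These generate $\mathbb W$, because for $n\ge1$ the element $w_{m,\pm(n+1)}$ is a nonzero multiple of $[w_{m-m',\pm n},w_{m',\pm1}]$ for a suitable $m'$. So the two images coincide.
\end{proof}

\begin{thebibliography}{CLLSS}

\bibitem[AB]{AB} D. Arinkin and R. Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. \textbf{10} (2010).

\bibitem[BFM]{BFM} R. Bezrukavnikov, M. Finkelberg and I. Mirkovi\'c, \emph{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. \textbf{141} (2005).

\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018).

\bibitem[BLM]{BLM} R. Bezrukavnikov, I. Losev and X. Ma, \emph{On the elliptic Hall category}, arXiv:2610.33992.

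\bibitem[BS]{BS} I. Burban and O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. \textbf{161} (2012).

\bibitem[BSW]{BSW} J. Brundan, A. Savage and B. Webster, \emph{On the definition of quantum Heisenberg category}, Algebra Number Theory \textbf{14} (2020).

\bibitem[CKL]{CKL} S. Cautis, J. Kamnitzer and A. Licata, \emph{Derived equivalences for cotangent bundles of Grassmannians via categorical $\mathfrak{sl}_2$ actions}, J. Reine Angew. Math. \textbf{675} (2013).

\bibitem[CLLSS]{CLLSS} S. Cautis, A. Lauda, A. Licata, P. Samuelson and J. Sussan, \emph{The elliptic Hall algebra and the deformed Khovanov Heisenberg category}, Selecta Math. \textbf{24} (2018), arXiv:1609.03506.

\bibitem[CW]{CW} S. Cautis and H. Williams, \emph{Canonical bases for Coulomb branches of 4d $\mathcal N=2$ gauge theories}, arXiv:2306.03023.

\bibitem[Del]{Del} P. Deligne, \emph{La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel}, in Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007.

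\bibitem[FF]{FF} M. Finkelberg and R. Fujita, \emph{Coherent IC-sheaves on type $A_n$ affine Grassmannians and dual canonical basis of affine type $A_1$}, Represent. Theory \textbf{25} (2021).

\bibitem[GN]{GN} E. Gorsky and A. Negu\c{t}, \emph{The trace of the affine Hecke category}, Proc. Lond. Math. Soc. \textbf{126} (2023).

\bibitem[Koi]{Koi} K. Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. \textbf{74} (1989).

\bibitem[Lur]{Lur} J. Lurie, \emph{Spectral algebraic geometry}, book draft, 2018.

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge University Press, 2003.

\bibitem[MoS]{MoS} Y. Mousaaid and A. Savage, \emph{Categorification of the elliptic Hall algebra}, arXiv:2104.07530.

\bibitem[MS]{MS} H. Morton and P. Samuelson, \emph{The HOMFLYPT skein algebra of the torus and the elliptic Hall algebra}, Duke Math. J. \textbf{166} (2017).

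\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007).

\bibitem[Neg]{Neg} A. Negu\c{t}, \emph{Hecke correspondences for smooth moduli spaces of sheaves}, Publ. Math. IH\'ES \textbf{135} (2022).

\bibitem[PS]{PS} M. Porta and F. Sala, \emph{Two-dimensional categorified Hall algebras}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[Sch]{Sch} O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, II}, Duke Math. J. \textbf{161} (2012).

\bibitem[SV11]{SV11} O. Schiffmann and E. Vasserot, \emph{The elliptic Hall algebra, Cherednik Hecke algebras and Macdonald polynomials}, Compos. Math. \textbf{147} (2011).

\bibitem[SV13]{SV13} O. Schiffmann and E. Vasserot, \emph{The elliptic Hall algebra and the $K$-theory of the Hilbert scheme of $\mathbb A^2$}, Duke Math. J. \textbf{162} (2013).

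\bibitem[Wey]{Wey} J. Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge University Press, 2003.

\bibitem[Zha]{Zha} Y. Zhao, \emph{A categorical quantum toroidal action on Hilbert schemes}, arXiv:2009.11267.

\end{thebibliography}

\end{document}
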